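\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Terminology}[equation]{Terminology}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\X}{\mathbb X}
\newcommand{\HH}{\mathbb H}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\sA}{\mathsf A}
\newcommand{\sN}{\mathsf N}
\newcommand{\sT}{\mathsf T}
\newcommand{\p}{\mathfrak p}
\newcommand{\n}{\mathfrak n}
\newcommand{\hdeg}{\widehat{\deg}\,}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

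\begin{document}

\title[Degrees $d\ge n+1$ and $d\ge n+2$]{Degrees $d\ge n+1$ and $d\ge n+2$ in the Conjecture of Green-Griffiths-Lang for Almost All Affine and Projective Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A general hypersurface of degree $d$ in $\C^n$ is of logarithmic general type exactly when $d\ge n+1$. In all these degrees and in every dimension, we prove the Green-Griffiths-Lang conjecture for almost every affine hypersurface: one proper algebraic subset contains all entire curves.

For almost every hypersurface of general type in $\P^n$, that is, of degree $d\ge n+2$, we obtain the same conclusion for all Brody curves, and more generally for all entire curves whose derivative is subexponential in their characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to bring the degree bound in the Green-Griffiths-Lang conjecture for hypersurfaces down to the threshold of general type.

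Let $V_d$ be the space of forms $F$ of degree $d$ in $X_0,\dots,X_n$, with coefficients $t=(t_s)$. Put $\X:=\{F=0\}\subset\P^n$ and $\HH:=\{X_0=0\}$. An \emph{entire curve} is a nonconstant holomorphic map defined on $\C$. With the Fubini-Study norm and the Nevanlinna characteristic $T_f$, call an entire curve $f$ \emph{tame} when:
\[
\liminf_{r\to\infty}\ \frac{\log\big(r+\max_{|z|\le r}\|f'(z)\|\big)}{T_f(r)}=0.
\]
Transcendental Brody curves are tame, and so is $f\circ\exp$ when $f$ is rational.

\begin{Theorem}\label{main}
Let $n\ge2$. For Lebesgue almost every $F\in V_d$:

\smallskip\noindent{\bf(1)} if $d\ge n+1$, all entire curves in the affine hypersurface $\X\setminus\HH\subset\C^n$ lie in one proper algebraic subset of it;

\smallskip\noindent{\bf(2)} if $d\ge n+2$, all tame entire curves in $\X$, hence all Brody curves, lie in one proper algebraic subset of $\X$.
\end{Theorem}

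These are all the degrees in which $K_\X+\HH$, respectively $K_\X$, is big.

For Zariski generic hypersurfaces, the bounds of Diverio-Merker-Rousseau~\cite{DMR} and Darondeau~\cite{Da} were lowered by Merker-Ta~\cite{MT} to $(\sqrt n\log n)^n$, then by B\'erczi-Kirwan~\cite{BK} to $O(n^4)$. Guo-Hou-Xie proved the conjecture for all surfaces~\cite{GHX2}. They also proved that almost every hypersurface of degree $d\ge2n-2$ is hyperbolic when $n$ is large, and they asked whether algebraic degeneracy holds almost everywhere in the range $n+2\le d\le2n-3$~\cite[\S1.8]{GHX1}. Part~(2) answers this for tame curves, and part~(1) settles the affine analogue for all entire curves.

Two limitations should be stated. We do not treat non-tame curves in the projective case. We also do not show that the exceptional equations lie in a proper algebraic subset of $V_d$.

The proof has an analytic half and an algebraic half. The jets of the curves lie in the leaves of an algebraic foliation. Along a disc of area $M$, these leaves are very close to algebraic varieties of degree $M^{O(1)}$ which depend on a \emph{bounded} number of parameters. For almost every $F$, they therefore move with $F$, to all orders, at polynomial cost. On the algebraic side, moving $F$ by multiples of a fixed form would then produce a foliation of positive slope on a log Calabi-Yau variety, which is impossible.

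Deforming a curve together with the hypersurface is an idea of Clemens, Ein and Voisin~\cite{Vo}. Riedl-Yang~\cite{RY} compare different dimensions, and \cite{GHX1} obtains first-order deformations from a measure on the equations. The other borrowed ideas are credited where they occur.

\section{Preliminary: Link with Foliations}\label{prelim}

Set $\Bbbk:=\overline{\mathbb Q}$. Put $\epsilon:=1$ in the affine case and $\epsilon:=0$ in the projective case, so that $d\ge n+2-\epsilon$.

\subsection*{Torsion forms}
Let $\cL\supset\Bbbk$ be a field with a derivation $\delta\colon a\mapsto a'$. It acts on $\Omega:=\Omega_{\cL/\Bbbk}$ by the Lie derivative, also written $\delta$, and by the contraction $\iota\colon\Omega\to\cL$. A form is \emph{torsion} when its successive derivatives span a finite-dimensional space. Let $\sT$ be the space of torsion forms and put $\sT^0:=\sT\cap\ker\iota$.

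Suppose that $\cL$ is generated by finitely many elements and their derivatives. When one more derivative of the generators is adjoined, the transcendence degree increases by an amount which is eventually a constant $r$. Differentiating minimal polynomials, one gets a finitely generated field $K_0$ and $v_1,\dots,v_r\in K_0$ such that:
\begin{equation}\label{tower}
\delta K_0\subset K_0+\textstyle\sum_i K_0\,v_i',\qquad \cL=\bigcup_jK_j,\qquad K_j:=K_0(v',\dots,v^{(j)}),
\end{equation}
the $v_i^{(j)}$ with $j\ge1$ being algebraically independent over $K_0$. We may replace $(K_0,v)$ by any $(K_j,v^{(j)})$.

For $j\ge0$, let $\Omega_j$ be the $\cL$-span of $dK_j$. For $j<0$, put $\Omega_j:=\{\omega\in\Omega_{j+1}:\delta\omega\in\Omega_{j+1}\}$. Then $\bigcap_j\Omega_j=\sT$. Moreover $\delta$ induces linear injections $\Omega_j/\Omega_{j-1}\to\Omega_{j+1}/\Omega_j$, which for $j\ge1$ send the basis $dv^{(j)}$ to $dv^{(j+1)}$. This defines compatible \emph{symbol maps} $\Omega_j\to\cL^r$, with kernels $\Omega_{j-1}$. In particular, the formation of torsion commutes with extension of scalars.

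A subspace $P\subset\Omega$ is \emph{involutive} when $dP\subset P\wedge\Omega$. The next fact is familiar in control theory~\cite{AMP}.

\begin{Lemma}\label{tors}
The finite-dimensional space $\sT^0$ is involutive.
\end{Lemma}

\proof
The linear map $\sT\to\Lambda^2(\Omega/\sT)$ induced by $d$ commutes with $\delta$. On the graded space of $(\Omega/\sT)^{\otimes2}$, the operator $\delta$ acts as multiplication by a sum of two indeterminates. So this module has no torsion, and $\sT$ is involutive.

If $\sT\neq\sT^0$, take $\tau\in\sT$ with $\iota\tau=1$. For $\omega\in\sT^0$ we have $d\omega\equiv\tau\wedge\omega_1$ modulo $\sT^0$. Since $\iota\,d\omega=\delta\omega\in\sT^0$, we get $\omega_1\equiv(\iota\omega_1)\tau$, whence $d\omega\equiv0$.
\endproof

\subsection*{Jets of families of leaves}
Fix $t$ with algebraically independent coordinates, outside the null set defined in Section~\ref{approx}. \emph{Assume that Theorem~\ref{main} fails for $t$.} Then there are curves $f_\nu$, of the kind considered, such that each proper subvariety of $\X$ defined over $\Bbbk(t)$ contains only finitely many of them. Composing with $\exp$ when necessary, we may take them transcendental.

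Write $x_i:=X_i/X_0$. After a diagonal extraction, each differential polynomial in $x$ over $\Bbbk[t]$ either vanishes on $f_\nu$ for all large $\nu$, or for no large $\nu$. Those of the first kind form a prime ideal. Let $\cK$ be the fraction field of the quotient. It contains the function field $\Bbbk(t,x)$ of the universal hypersurface, and $\delta t=0$, $\delta x\ne0$.

By Lemma~\ref{tors}, there is a smooth affine variety $Z^0$ with $t,x\in\cO(Z^0)\subset\cK$, on which $\sT^0$ is the conormal space of a foliation. After shrinking, $Z^0$ has \'etale coordinates $(t,g_1,\dots,g_u,y_1,\dots,y_q)$, and the foliation is spanned by commuting regular vector fields $e_i$ with:
\[
e_it=0,\qquad e_ig_j=\delta_{ij},\qquad \delta=\textstyle\sum_i g_i'\,e_i\ \text{ on }\cO(Z^0).
\]
Choose a differential polynomial $a_0\ne0$ such that the subring $\cR:=\Bbbk[t,x,x',\dots][1/a_0]$ of $\cK$ contains $\cO(Z^0)$.

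For each nonzero multi-index $\alpha$, introduce variables $\xi_{i,\alpha}$, which stand for the derivatives $\partial_t^\alpha y_i$ in a family of leaves. Put:
\[
\cA:=\cO(Z^0)[\xi],\qquad \cB:=\cR[\xi].
\]
Let $\partial_s$ be the total derivative on $\cA$ with respect to $t_s$, at fixed $g$. Extend the $e_i$ to $\cA$ so that they commute with the $\partial_s$, and extend $\delta$ to $\cB$ by $\delta\xi:=\sum g_i'e_i\xi$. The \emph{contact forms} are:
\[
da-\textstyle\sum_i(e_ia)\,dg_i-\sum_s(\partial_sa)\,dt_s\qquad(a\in\cA).
\]
At a point of $\operatorname{Spec}\cB$, a \emph{contact frame} is a family of tangent vectors $\eta_s$ which kill the contact forms and satisfy $\eta_st_{s'}=\delta_{ss'}$.

\begin{Terminology}
Let $\D$ be the open unit disc, with coordinate $\zeta$, over a complete algebraically closed non-archimedean field on which $\Bbbk$ is trivially valued. An \emph{admissible disc} is a $\Bbbk$-homomorphism $\phi$ from $\cB$ to the meromorphic functions on $\D$ with the following properties.
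\begin{itemize}
\item It carries $\delta$ to $d/d\zeta$.
\item If $\epsilon=1$, the $\phi(x_i)$ have no poles.
\item Outside a discrete set not containing $0$, no $\phi(a)$ has a pole, and at each point there is a contact frame with $|\eta_sa|\le|\phi(a)(\zeta)|$ for all $a\in\cB$.
\end{itemize}
\end{Terminology}

Here is the algebraic half. It is proved in Sections~\ref{degrees}--\ref{final}.

\begin{Proposition}\label{alg}
Let $\p\subset\cB$ be a $\delta$-stable prime ideal with $\p\cap\cR=0$. There exist a finite set $\mathfrak f\subset\p$, an element $\beta\in\cB\setminus\p$, an integer $m$, and finitely many elements $\sigma,c_1,c_2,\dots$ of $\cB[1/\beta]$, with $\sigma\not\equiv0\bmod\p$ and $\delta c_i\equiv0\bmod\mathfrak f$, having the following property. Every admissible disc with $\phi(\mathfrak f)=0$ and $\phi(\beta)(0)\ne0$ satisfies, at $\zeta=0$:
\[
|\sigma|\cdot\max_i(1,|x_i|)\cdot\max(1,|1/a_0|)\le\max_i(1,|c_i|)^m.
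\]
\end{Proposition}

\subsection*{Choice of radii}
Exhaust $\cR$ by finitely generated algebras $\cR_\nu$ containing $\cO(Z^0)$ and the $g_i'$. Put $\cB_\nu:=\cR_\nu[\xi_{i,\alpha}:|\alpha|\le\nu]$, and exhaust $\cB$ by finite sets $\cS_\nu\subset\cB_\nu$. After a further extraction, $f_\nu$ satisfies the relations of $\cR_\nu$, and its meromorphic lift to $Z^0$ is tangent to the foliation. Choose a point $o=o_\nu\in\C$ at which $f_\nu$ avoids $\HH$, and which is not a zero of any differential polynomial over $\Bbbk[t]$ that does not vanish identically on $f_\nu$.

Fix $f=f_\nu$, and let $D_R$ be the disc of radius $R$. Until the end of this section, constants $C$ may depend on $\nu$ but not on $R$.

There are arbitrarily large $R$ and $M\ge R$, with $\log M/T_f(R)$ arbitrarily small, such that:
\begin{itemize}
\item $f$ has area $\le M$ on $D_{R+1/M}$;
\item $\|f'\|\le M$ on the annulus $\big||z|-R\big|\le1/M$, and on all of $D_{R+1/M}$ if $\epsilon=0$.
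\end{itemize}
For $\epsilon=0$, this is tameness. For $\epsilon=1$, Borel's lemma gives large $r$ with $T_f(r+1/T_f(r))\le2T_f(r)$. Cut the annulus of width $1/(2T_f(r))$ beyond $r$ into $CrT_f(r)^2$ equal annuli. One of them has small area. A holomorphic disc of small area has bounded derivative at its center, so $M=(rT_f(r))^4$ works.

Lift $f$ to a nowhere vanishing $\mathbf f=(f_0,\dots,f_n)$ with $\|\mathbf f\|=1$ on $\partial D_{R+1/M}$. Take $e$ such that $f_0^ea_0(f)$ is a polynomial in $\mathbf f$ and its derivatives, and put $\sA:=f_0^{e+1}a_0(f)$. For $a\in\cR$ and $l$ large, $\sA^la$ is a homogeneous polynomial of degree $l(e+1)$ in $\mathbf f$ and its derivatives.

Let $\gamma\ge0$ be the Green potential on $D_R$ of the area form of $f$, normalized by $\gamma(0)=T_f(R)$. Put:
\[
\lambda_0:=\log\big(\|\mathbf f\|/|f_0|\big),\qquad h:=\gamma+\lambda_0 .
\]
The function $h$ is positive, and harmonic off the zeros of $f_0$. The formulas of Green and Poisson give the following.
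\begin{itemize}
\item $h(o)\ge\frac12T_f(R)-C$, and $\gamma\le1$ within distance $M^{-C}$ of $\partial D_R$.
\item If $\epsilon=0$, the functions $\gamma$, $\log\|\mathbf f\|$ and their gradients are bounded by $M^C$.
\item If $\epsilon=1$, the same holds for $h$ and $\log|f_0|$, at distance $\ge M^{-C}$ from $\partial D_R$.
\end{itemize}

Here is the analytic half. It is proved in Section~\ref{approx}.

\begin{Proposition}\label{ana}
Let $b$ be a fixed large power of $M$, and let $R$ be large. There exist meromorphic functions $\xi_{i,\alpha}(z)$ on $D_R$ and, whenever $|\sA(z)|\ge e^{-2b}$, a complex point $w(z)$ of $\operatorname{Spec}\cB_\nu$ above the jet of $f$ at $z$, such that:

\smallskip\noindent{\bf(a)} at $w(z)$ there is a contact frame with $|\eta_sa|\le M^C|a(w(z))|$ for all $a\in\cS_\nu$;

\smallskip\noindent{\bf(b)} $\sA^l\xi_{i,\alpha}$ is holomorphic and bounded by $e^{-b}+M^C\sum_a|\sA^la|$, where the integer $l$ and the finite set of elements $a\in\cR$ depend only on $\alpha$;

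\smallskip\noindent{\bf(c)} where $|\sA|\ge e^{-\sqrt b}$, the values $\xi_{i,\alpha}(z)$ and $\xi_{i,\alpha}'(z)$ differ by at most $e^{-b/2}$ from those of $\xi_{i,\alpha}$ and $\delta\xi_{i,\alpha}$ at $w(z)$.
\end{Proposition}

\section{End of Proof of Theorem~\ref{main}}

We admit Propositions~\ref{alg} and~\ref{ana}. On the set where $1+\lambda_0+\log^+|1/a_0|\le h/4$, we have $\gamma>1$, $h\le M^C$ and $|\sA|\ge e^{-M^C}$. Take for $\sqrt b$ a larger power of $M$.

For each $\nu$, we can then choose $R$ so large that some number $\kappa\ge\nu^2$ has these properties:
\begin{itemize}
\item $\kappa\le h(o)/\nu$, and all the powers $M^C$ met so far are $\le e^{\kappa/\nu^2}$;
\item $\lambda_0\le\kappa$ on the unit disc about $o$;
\item $|a(o)|\ge e^{-\kappa}$ for every $a\in(\cS_\nu\cap\cR)\cup\{a_0\}$ which does not vanish at $o$.
\end{itemize}
Every $a\in\cB$ is now a meromorphic function on $D_R$. From here on, constants do not depend on $\nu$, and statements about a fixed $a$ or a fixed $\theta$ are meant for all large $\nu$.

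Put $\varrho:=e^{-\kappa/\nu}$ and:
\[
\lambda:=\kappa+\lambda_0+\log^+|1/a_0|,\qquad U_\theta:=\{z\in U^0_\theta:\lambda<\theta h\}\qquad(0<\theta\le1/4).
\]
Here $U^0_\theta:=D_R$ if $\epsilon=0$. If $\epsilon=1$, then $U^0_\theta$ is the connected component of $o$ in $\{\kappa+\lambda_0<\theta h\}$. The set $U_\theta$ contains $o$. Its closure is compact in $D_R\setminus\{\sA=0\}$. By~(c), for fixed $a\in\cB$:
\begin{equation}\label{err}
|a(z)-a(w(z))|+|a'(z)-(\delta a)(z)|\le e^{-h(z)}\qquad(z\in U_{1/4}).
\end{equation}

\begin{Lemma}\label{local}
Let $\theta$ be small, let $z\in\overline{U_\theta}$, and put $s:=\theta h(z)$, $\sA_z:=\sA/f_0(z)^{e+1}$. Then $|\sA_z(z)|\ge e^{-s}$. On the disc of radius $\varrho$ about $z$:
\begin{itemize}
\item $h\ge h(z)/2$;
\item for $a\in\cB$, some $\sA_z^la$ is holomorphic and bounded by $e^{Cs}$, where $l,C$ depend only on $a$;
\item for $K\ge1$, the points where $|\sA_z|\ge e^{-Ks}$ lie in $U_{CK\theta}$.
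\end{itemize}
\end{Lemma}

\proof
The first two inequalities follow from the definitions and the gradient bounds. We claim that $\|\mathbf f/f_0(z)\|\le e^{2s}$ on the disc of radius $2\varrho$.

For $\epsilon=0$, this follows from the gradient bound on $\log\|\mathbf f\|$. For $\epsilon=1$, consider the subharmonic function $\kappa+\lambda_0-\theta h$ on a disc of radius $M^{-C}$ about $z$. It is $\le M^C$, and it is $\le0$ on a continuum joining $z$ to the boundary. By Beurling's projection theorem~\cite[Chapter~3]{Ah}, it is $\le1$ on the disc of radius $2\varrho$. This gives the claim, and also shows that this disc lies in $U^0_{2\theta}$.

Since $s\ge\kappa$, the Cauchy inequalities bound each fixed derivative of $\mathbf f/f_0(z)$ by $e^{3s}$. With~(b), this proves the second item. Finally, both factors $f_0/f_0(z)$ and $(f_0/f_0(z))^ea_0$ of $\sA_z$ are bounded by $e^{Cs}$. A lower bound on $|\sA_z|$ therefore gives an upper bound on $\lambda$.
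\endproof

In particular $|a|\le e^{C\theta h}$ on $U_\theta$. Hence:
\[
\n:=\big\{a\in\cB:\ \text{for some }\theta>0,\ \ |a|\le e^{-\theta h}\text{ on }U_\theta\big\}
\]
is a radical ideal. It is $\delta$-stable: for $z\in U_{\theta'}$ with $\theta'\ll\theta$, apply the Cauchy inequalities on the disc of radius $\varrho e^{-C\theta'h(z)}$, and use~\eqref{err}. Evaluation at $o$ shows that $\n\cap\cR=0$.

So there is a minimal prime $\p$ over $\n$ with $\p\cap\cR=0$. In characteristic zero, it is automatically $\delta$-stable. Apply Proposition~\ref{alg} to it. By minimality, after replacing $\beta$ by a multiple outside $\p$, we have $\beta\mathfrak f\subset\n$. Put:
\[
\psi:=\log|\sigma|-\tfrac m2\log\big(1+\textstyle\sum|c_i|^2\big).
\]

\begin{Lemma}\label{point}
Let $\eta>0$. For all small $\theta$, one has $\psi\le\kappa-\lambda+\eta\theta h$ at every point of $\overline{U_\theta}$ where $|\beta|\ge e^{-\theta h}$.
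\end{Lemma}

\proof
Otherwise, there are counterexamples $z_i$ with $\theta_i\to0$ and with $\nu_i$ growing as fast as we please. Put $s_i:=\theta_ih(z_i)$ and fix a nonprincipal ultrafilter. The complex sequences of size $e^{O(s_i)}$, with the seminorm $\exp\lim(\log|\zeta_i|)/s_i$, form a complete algebraically closed non-archimedean field, once the sequences of seminorm $0$ are divided out.

By Lemma~\ref{local}, the Taylor series of $\sA_{z_i}^la$ at $z_i$ defines a bounded analytic function on $\D$. Its values and derivatives are represented by the complex ones at the points $z_i+\zeta_i$. We obtain a homomorphism $\phi$, with poles only at the zeros of the limit of $\sA_{z_i}$.

Away from these zeros, $z_i+\zeta_i\in U_{O(\theta_i)}$ and $h(z_i+\zeta_i)/s_i\to\infty$. Hence $\phi(\n)=0$, and $\phi$ is admissible by~(a) and~\eqref{err}. Since $\phi(\beta)(0)\ne0$, we have $\phi(\mathfrak f)=0$. Proposition~\ref{alg} gives $\psi\le\kappa-\lambda+o(s_i)$ at $z_i$, a contradiction.
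\endproof

Choose an integer $K$ with $|\beta|\le e^{(K-1)\theta h}$ on all $U_\theta$. Take $\eta:=1/(2K)$ and $\theta$ small. On the open set $U:=U_\theta\cap\{|\beta|>e^{-\theta h}\}$, consider:
\[
\Psi:=K\psi+\log|\beta|+\theta h/2.
\]
At a boundary point, either $\lambda=\theta h$ or $|\beta|=e^{-\theta h}$. In both cases Lemma~\ref{point} gives $\Psi\le K\kappa$.

Inside $U$, we have $|c_i'|\le e^{-\theta h}\le e^{-\kappa}$, because a power of $\beta$ multiplies $\delta c_i$ into $\n$. So the Laplacian of $\Psi$ is $\ge-Ce^{-2\kappa}\ge-R^{-2}$. The maximum principle yields $\Psi\le K\kappa+1$ on $U$.

Take $l$ large and put $a:=\beta^l\sigma\in\cB\setminus\p$. For $\theta'<\theta$, we have $\psi\ge\log|a|-C\theta'h$ and $\kappa\le\theta'h$ on $U_{\theta'}\cap U$. Hence:
\[
\log|a^K\beta|\le(C\theta'-\theta/2)\,h
\]
there. The same inequality holds on $U_{\theta'}\setminus U$, where $|\beta|\le e^{-\theta h}$. Taking $\theta'$ small, we get $a^K\beta\in\n\subset\p$. This contradiction proves Theorem~\ref{main}.\qed

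\section{Approximations of Leaves}\label{approx}

The \emph{complexity} of a semialgebraic set bounds the number and the degrees of the polynomials which define it. In a fixed number of variables, quantifier elimination, semialgebraic choice and differentiation increase complexity polynomially, by cylindrical decomposition~\cite[Chapter~11]{BPR}. The next lemma is in the spirit of Yomdin's quantitative Sard theorem~\cite{YC}.

\begin{Lemma}\label{sard}
Let $Z,Z'$ be affine varieties over $V_d$, and let $\cS$ be a finite set of regular functions on the space of $\nu$-jets of sections of $Z'$. For each $m$, let $\cS'_m$ be a list of $m^{O(1)}$ regular functions on $Z\times Z'$, of degree $m^{O(1)}$. There is $C$ such that the following holds for almost every $t$ and all large $m$.

Through every $p\in Z_t$ passes a $(\nu+1)$-jet of section $\hat p(\tau)$, such that through every $w\in Z'_t$ passes a $(\nu+1)$-jet of section $\hat w(\tau)$ satisfying, at $\tau=0$:
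\[
\begin{aligned}
|\partial_\tau^\alpha\varphi(\hat p,\hat w)|&\le m^C|\varphi(p,w)|&&(\varphi\in\cS'_m,\ |\alpha|\le\nu+1),\\
|\partial_\tau\varphi(j^\nu\hat w)|&\le m^C|\varphi(j^\nu\hat w)|&&(\varphi\in\cS).
\end{aligned}
\]
\end{Lemma}

\proof
First let $\varphi$ be a real semialgebraic function of complexity $Q$ on a bounded interval. On each of $Q^{O(1)}$ subintervals, either $\varphi=0$, or $\varphi$ is smooth, monotone, nonvanishing and satisfies an equation $\sum a_i\varphi^i=0$ of degree $\le Q$. Remove the $\eta$-neighborhoods of the complex roots of the nonzero $a_i$.

At each point, the two largest terms of the equation have ratio $\le Q$. So $\log|\varphi|$ stays within $\log Q$ of one of $Q^2$ functions, whose derivatives are $\le2Q/\eta$. Its variation is thus $\le Q^{O(1)}/\eta$. Hence $|\varphi'|\le Q^{O(1)}\eta^{-2}|\varphi|$ outside a set of length $Q^{O(1)}\eta$. By iteration and Fubini, such an estimate holds for complex functions of several real variables and their derivatives of any fixed order.

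Now fix a ball in $V_d$. For given $m$ and $C$, the set of bad $t$ is semialgebraic, of complexity $m^{O(1)}$ independent of $C$. On it, choose semialgebraically a point $p(t)$ for which the assertion fails. Off a null set, $p$ is real analytic. Let $\hat p$ be the holomorphic part of its Taylor expansion; it is a jet of section. Choose next, semialgebraically, a point $w(t)$ for which this $\hat p$ fails, and define $\hat w$ in the same way.

Apply the first estimate to the functions $\varphi(p(t),w(t))$ and $\varphi(j^\nu\hat w(t))$. For $C$ large, all the required inequalities hold outside a set of measure $O(m^{-2})$. So the bad set has measure $O(m^{-2})$, and the Borel-Cantelli lemma concludes.
\endproof

Put $L:=\lceil m^{1+1/(2u)}\rceil$, and fix one coordinate $y=y_i$. For large $m$ and every $p\in Z^0$, a count of dimensions gives a nonzero polynomial $P_p(g,y)$ of degree $\le m$ with:
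\[
(e^\alpha P_p)(p)=0\qquad(|\alpha|<L).
\]
One can find $P_p$ among the values at $p$ of a list of $m^{O(1)}$ polynomial maps of degree $m^{O(1)}$. Indeed, solve the system by Cramer's rule at the generic point. Then repeat on each component of the locus where the minor used vanishes. There are at most $\dim Z^0$ repetitions, and B\'ezout's theorem bounds the number of components.

For $p'\in Z^0$, let $Y_{p'}(g)$ be the Taylor polynomial of degree $L$ of $y$ on the leaf through $p'$. Apply Lemma~\ref{sard} to $Z:=Z^0$ and $Z':=\operatorname{Spec}\cR_\nu$, with the following functions.

The list $\cS'_m$ consists of the coefficients of the polynomials in $(v,s)$:
\[
P_p\big(g(p')+v,\ Y_{p'}(g(p')+v)+s\big),
\]
for all $i$ and all maps in the lists above, where $p'\in Z^0$ is the image of $w$.

A jet of section $\hat w(\tau)$ determines a jet of family of leaves $y=\hat y(\tau,g)$, hence values $\xi_\alpha=\partial_\tau^\alpha\hat y$. In this way the elements of $\cS_\nu$ become functions on jets. They form $\cS$.

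Up to isomorphism, there are only countably many such data over $\Bbbk$. \emph{The null set announced in Section~\ref{prelim} is the union of the null sets given by Lemma~\ref{sard} for all of them.}

\proof[Proof of Proposition~\ref{ana}]
Let $p(z)\in Z^0$ be the lift of $f$, and take $p:=p(o)$. We work at points $z\in D_{R+1/(4M)}$ with $|\sA(z)|\ge e^{-2b}$. The coordinates of $p(z)$ are then $\le e^{Cb}$. Put:
\[
\rho:=e^{-C_1b},\qquad \varsigma:=e^{-b^2},\qquad m:=\lceil M^{C_2}\rceil,
\]
with $C_1$ and then $C_2$ large.

Lemma~\ref{sard} provides $\hat p$ and, for each $z$, a jet $\hat w_z$ through the jet of $f$. Let $\hat y_z(\tau,g)$ be the corresponding family of leaves, and $\hat Y_z(\tau,g)$ the family of their Taylor polynomials. The point $w(z)$ is given by $\xi_\alpha=\partial^\alpha_\tau\hat y_z(0,g(z))$. Its derivatives along $\hat w_z$ form a contact frame, which proves~(a).

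We may assume that $\cS'_m$ contains the coordinates of $Z^0$. Then $|\xi_\alpha(w(z))|$ is at most $m^C$ times a fixed polynomial in the moduli of the coordinates of $p(z)$. Also, the $\tau$-coefficients of $\hat y_z$ and $\hat Y_z$ are holomorphic and $\le\rho^{-1}$ for $|g-g(z)|\le\rho^{1/2}$. They differ by at most $e^{-L}$ for $|g-g(z)|\le4\rho$.

\smallskip\emph{Step 1: size of $P_p$ near the curve.} Normalize $P_p$ so that its largest coefficient is $1$, and put:
\[
\Psi_z(\tau,g,s):=P_{\hat p(\tau)}\big(g,\hat Y_z(\tau,g)+s\big).
\]
Let $\|\cdot\|_z$ be the supremum at $\tau=0$ over the polydisc $|g-g(z)|\le\rho$, $|s|\le\varsigma$. We claim that:
\begin{equation}\label{three}
\|\partial^\alpha_\tau\Psi_z\|_z\le\rho^{-C}\|\Psi_z\|_z,\qquad
\|\Psi_z\|_z\ge\varsigma^{3m},\qquad
\big\|\Psi_z|_{s=0}\big\|_z\le\varsigma^{4m}.
\end{equation}
The first inequality follows from Lemma~\ref{sard}, with Bernstein's inequality to account for the motion of the center. The second holds because the supremum is taken over a set which contains a polydisc of radius $\varsigma^2$ in $(g,y)$.

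For the third, consider $\sA^{C(m+|\alpha|)}(e^\alpha P_p)(p(z))/\alpha!$. This function is holomorphic and $\le M^{C(m+|\alpha|)}$ on $D_{R+1/(2M)}$, and it vanishes to order $L-|\alpha|$ at $o$. Apply the Schwarz lemma, then sum the Taylor series along the leaf. This gives the bound $\exp(Cbm-L/M^C)$, which is $\le\varsigma^{4m}$ when $C_2$ is large.

\smallskip\emph{Step 2: nearby families agree.} Let $|z'-z|\le\rho^2$. Then $p(z')$ is on the same local leaf as $p(z)$, and $|g(z')-g(z)|\le\rho^{3/2}$. Write $\hat Y_{z'}-\hat Y_z=\sum\varepsilon_\alpha(g)\tau^\alpha$. We have $|\varepsilon_0|\le2e^{-L}$ and:
\[
\Psi_{z'}(\tau,g,s)=\Psi_z\big(\tau,g,s+\textstyle\sum\varepsilon_\alpha\tau^\alpha\big).
\]
Let $g$ range over the ball of radius $\rho^{5/4}$ about a point where $\|\Psi_z\|_z$ is attained. By Bernstein's inequality, $\|\Psi_{z'}\|_{z'}\le2\|\Psi_z\|_z$, and the upper bounds~\eqref{three} for $z$ and $z'$ persist on this ball up to a factor $2$. On the same ball:
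\[
\sup_{|s|\le\varsigma}|\partial_s\Psi_z(0,g,s+\varepsilon_0)|\ge\|\Psi_z\|_z/(4\varsigma),
\]
since $\Psi_z$ is negligible at $s=0$. The operator $\partial_s$ has norm $\le m/\varsigma$. Comparing the coefficients of $\tau^\alpha$, we get $|\varepsilon_\alpha|\le\varsigma\rho^{-C}$ on this ball, by induction on $|\alpha|$. Hadamard's three-circles theorem then gives $|\varepsilon_\alpha(g(z'))|\le\varsigma^{1/3}$.

\smallskip\emph{Step 3: gluing.} The functions $z'\mapsto\partial_\tau^\alpha\hat y_z(0,g(z'))$ are holomorphic for $|z'-z|<\rho^2$, and they solve $\xi'=\delta\xi$ exactly. By Step~2, they are within $\varsigma^{1/4}$ of $\xi(w(z'))$.

Glue them by a partition of unity. Multiply by $\sA^l\chi(e^b|\sA|)$, where $\chi$ is a smooth function equal to $0$ below $1$ and to $1$ above $2$. The $\bar\partial$ of the result has two parts. The part coming from the partition has $C^1$ norm $\le\varsigma^{1/5}$. The part coming from $\chi$ is supported in $\{|\sA|\le2e^{-b}\}$, and is $\le e^{-2b}$ if $l=l(\alpha)$ is large. Subtract the Cauchy transform and divide by $\sA^l$. This gives~(b) and~(c).
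\endproof

\section{Degrees on Fields and Positivity of Involutive Systems}\label{degrees}

A \emph{model} of a field $\cL\supset\Bbbk$ is a smooth projective $\Bbbk$-variety $Z$ with an embedding $\Bbbk(Z)\subset\cL$. A model is \emph{higher} than $Z$ when it maps onto $Z$ compatibly with the embeddings. Divisors and bundles are identified with their pullbacks.

\begin{Terminology}
A \emph{degree} on $\cL$ is a compatible family of homomorphisms $\deg\colon\operatorname{Pic}Z\to\mathbb R$, nonnegative on effective divisors.
\end{Terminology}

On each model, a degree is a movable class. This is a globally valued field in the sense of~\cite{BDHS}. The \emph{height} of a point of $\P^m(\cL)$ is the degree of the pullback of $\cO(1)$. The height of a subspace of $\cL^m$ is that of its Pl\"ucker point. The elements of height zero form a subfield $\cL_0$, algebraically closed in $\cL$, and the points of height zero are those defined over $\cL_0$.

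A \emph{lattice} is a finite-dimensional $\cL$-space, given as the generic fiber of a vector bundle on a model. Subspaces become subbundles on higher models. So subspaces and quotients are lattices, and the degree is additive.

A linear map of lattices has a polar divisor on a high model. We call it \emph{integral} when this divisor has degree zero. An integral bijection $E\to E'$ gives $\deg E\le\deg E'$. So an integral map vanishes if $\mu_{\min}(E)>\mu_{\max}(E')$.

Write $E^{>c}$ for the piece of the Harder-Narasimhan filtration with slopes $>c$. We shall use:
\[
\mu_{\max}(E\otimes E')\le\mu_{\max}(E)+\mu_{\max}(E'),
\]
which holds for a movable class on any smooth projective variety~\cite[Theorem~4.2]{GKP}.

Fix a reduced divisor $D$, possibly empty, on some model. From now on, we use only higher models on which its preimage, still written $D$, has simple normal crossings. Let $\Omega_Z\subset\Omega$ be the lattice of forms on $Z$ with logarithmic poles along $D$. For a subspace $P\subset\Omega$, let $\Omega_Z/P$ be its image in $\Omega/P$.

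The degree of a finite-dimensional subspace $I\subset\Omega_Z/P$ increases with $Z$. Call $\hdeg I\in\mathbb R\cup\{+\infty\}$ its limit. It is additive: $\hdeg I'=\hdeg I+\hdeg(I'/I)$.

\begin{Lemma}\label{HN}
Let $P$ be involutive and let $c\le0$. Let $P^c\subset\Omega$ be the union of the preimages of all $(\Omega_Z/P)^{>c}$. Then $\mu_{\max}(\Omega_Z/P^c)\le c$ for every $Z$, and $P^c$ is involutive.
\end{Lemma}

\proof
For high $Z'$, the lattice $\Omega_Z/P^c$ injects integrally into the quotient of $\Omega_{Z'}/P$ by its piece of slopes $>c$. This gives the first assertion. Next, $d$ induces an integral linear map $(\Omega_Z/P)^{>c}\to\Lambda^2(\Omega_{Z'}/P^c)$. Its target has slopes $\le2c\le c$, so it vanishes.
\endproof

For $P=0$, we write $\Omega^{>c}$ instead of $P^c$, and $\Omega^+:=\Omega^{>0}$.

The next proposition adapts the algebraicity theorems of Bost~\cite{Bo} and Bogomolov-McQuillan~\cite{BM} to infinite towers. It uses the following theorem of Campana-P\u aun~\cite[Theorem~1.3]{CP}: \emph{if $(Z,B)$ is a projective simple normal crossings pair with $K_Z+B$ pseudoeffective, then every torsion-free quotient of $\Omega^1_Z(\log B)$ has nonnegative degree on every movable class.}

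\begin{Proposition}\label{miy}
Let $k_0\subset\cL_0$ be finitely generated. Let $(Y,\Delta)$ be a projective simple normal crossings pair over $k_0$, with $K_Y+\Delta$ effective and $k_0(Y)\subset\cL$. Assume that, on a high model, $\Delta$ lies in the union of $D$ and of a divisor of degree zero. If $P\supset dk_0$ is involutive, then the span $I$ of $d(k_0(Y))$ in $\Omega/P$ satisfies $\hdeg I\ge0$.
\end{Proposition}

\proof
\emph{Step 1: reduction.} Take $g_1,\dots,g_r\in k_0(Y)$ whose differentials form a basis of $I$. The elements $a\in\cL$ with $da\equiv\sum e_i(a)\,dg_i$ modulo $P$, for some $e_i(a)\in\cL$, form a field. Involutivity gives $\sum de_i(a)\wedge dg_i\equiv0$. So the $e_i$ are commuting derivations of this field.

Replace $\cL$ by this field and $D$ by $\Delta$. This can only lower $\hdeg I$, and now $I=\Omega/P$. If $\hdeg I<0$, then $P^c\ne\Omega$ for some $c<0$. Replace $P$ by $P^c$ and choose the $g_i,e_i$ again. Then $r\ge1$, and $\mu_{\max}(\Omega_Z/P)\le c<0$ for all $Z$.

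\smallskip\emph{Step 2: algebraicity.} Let $\Theta$ be very ample on a model of $k_0(Y)$. Let $(Q_a)$ be a basis of $H^0(m\Theta)$, viewed as functions. Put:
\[
E^j:=\big\{(c_a):\ \textstyle\sum_a c_a\,e^\alpha Q_a=0\ \text{ for }|\alpha|<j\big\}\subset H^0(m\Theta)\otimes\cL .
\]
Differentiation of $(c_a)$ gives integral injections $E^j/E^{j+1}\to(\Omega_Z/P)\otimes E^{j-1}/E^j$, for high $Z$. Hence $\mu_{\max}(E^j/E^{j+1})\le m\deg\Theta+jc$.

On the other hand, $\dim E^0/E^j=O(j^r)$. With $E^\infty:=\bigcap E^j$, we also have $\deg E^0/E^\infty\ge0$, because $E^0$ is trivial. These facts force $\dim E^0/E^\infty=O(m^r)$.

The space $E^\infty$ is stable under the $e_i$, hence defined over their field of constants. So $k_0(Y)$ has transcendence degree $r$ over that field. We therefore obtain a fibration of models $\pi\colon Z\to W$ with the following properties. The field $\Bbbk(W)$ contains $k_0$ and consists of constants. The field $\Bbbk(Z)$ is generated by $\Bbbk(W)$ and $k_0(Y)$. The space $\Omega/P$ is the space of relative forms.

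The generic fiber of $\pi$ is birational to a member of a covering family of subvarieties of $Y$. By adjunction, its logarithmic canonical divisor is effective.

\smallskip\emph{Step 3: positivity.} By toroidalization~\cite[Theorem~2.1]{AK}, we may modify $Z$ and $W$ so that the following holds. There are simple normal crossings divisors $B_W$ and $B_Z\supset B:=\Delta\cup\pi^{-1}B_W$, such that $\pi^*\Omega^1_W(\log B_W)$ is a subbundle of $\Omega^1_Z(\log B_Z)$. It is then a subbundle of $\Omega^1_Z(\log B)$ too. Let $\mathcal Q$ be the quotient.

Adding a general very ample divisor to $B_W$ leaves $\mathcal Q$ unchanged, and can make $K_Z+B$ effective. Thus $\deg\mathcal Q\ge0$, by Campana-P\u aun.

It remains to compare $\mathcal Q$ with $\Omega_{Z'}/P$. On each of finitely many charts, take an equation $w\in\Bbbk(W)$ of $B_W$, and equations $v$ of the components of $\pi^{-1}B_W$. Given $p_0$, let $Z'$ be a model on which all the functions $v^p/w^q$, with $1\le p\le p_0$ and $0\le q\le p_0$, are morphisms to $\P^1$.

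Along any prime divisor over the chart, $0\le\operatorname{ord}v\le\operatorname{ord}w$. By Dirichlet's theorem, one of the functions $\varphi=(v^p/w^q)^{\pm1}$ has order between $0$ and $(\operatorname{ord}w)/p_0$. Now $dv/v\equiv\pm d\varphi/(p\varphi)$ modulo $P$. So the map $\mathcal Q\to\Omega_{Z'}/P$ has poles bounded by $\pi^*B_W/p_0$. Hence $rc\ge-r\deg(\pi^*B_W)/p_0$, which is false for large $p_0$.
\endproof

\section{Majorations of Symbols}\label{symbols}

In this section and the next, $\cL$ is a differentially algebraic extension of $\cK$. Let $A$ be the pullback of $\cO_{\P^n}(1)$. Let $D$ be the preimage of $\HH$ if $\epsilon=1$, and $D:=\emptyset$ otherwise. We assume that a degree is given such that:
\begin{equation}\label{hyp}
\deg A=1,\qquad \iota\colon\Omega_Z\to\cL\ \text{ is integral for all }Z,\qquad \ker\delta\subset\cL_0 .
\end{equation}
Then, off a divisor of degree zero on a higher model, each derivative of a regular function or of a local section of $\Omega_Z$ is regular. So is each derivative of the logarithm of a local equation of a component of $D$.

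\begin{Proposition}\label{roth}
Under~\eqref{hyp}, one has $\Omega^+\subset\sT^0$.
\end{Proposition}

The core of the proof is a singular version of Demailly's existence theorem for jet differentials~\cite{De}. We use an auxiliary polynomial whose partial degrees are nearly equal in finitely many bases. This device is described in~\cite[\S1.4]{GHX3}, where it is traced to work of OpenAI on Witt jets.

\begin{Lemma}\label{sym}
Suppose that $\cL$ is as in~\eqref{tower}. If the symbol map $\Omega_Z\cap\Omega_j\to\cL^r$ is onto, then the quotient lattice $G$ has $\deg G\le0$.
\end{Lemma}

\proof
Cover a high model by finitely many affine charts. On each chart, choose regular sections $\omega_1,\dots,\omega_r$ of $\Omega_Z\cap\Omega_j$ whose symbols form a basis of $G$. They are the rows of a matrix $\Gamma$. After principalizing the ideals of minors and refining the cover, we may assume that $\Gamma=\operatorname{diag}(d_i)\,B$, where $B$ is regular and invertible on the chart.

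Each $\omega_i$ is a finite sum $\sum a\,dg$. Here $a$ is regular, and $g$ is either regular or the logarithm of a local equation of a component of $D$. Enlarge $K_0$ so that it contains the function field of the model, and so that $j=-s\le0$.

\smallskip\emph{Step 1: local coordinates on jets.} Put $Y_{i,l}:=v_i^{(s+l)}$ for $l\ge1$, and give it weight $l$. These variables are algebraically independent over $K_s$. For $\omega_i=\sum a\,dg$ and $J:=l+2s$, put:
\[
U_{i,l}:=\sum\ \sum_{k=0}^s\binom Jk\,a^{(k)}g^{(J-k)}\ \in K_s[Y].
\]
It is regular over the chart, off a divisor of degree zero. By Leibniz's rule, $dU_{i,l}\equiv\delta^J\omega_i$ modulo $\Omega_{s+l-1}$. Hence:
\[
U_{i,l}=\textstyle\sum_{i'}\Gamma_{ii'}Y_{i',l}+\text{a polynomial in the variables of weight}<l .
\]

Write $\delta=\partial_0+\sum v_i'\partial_i$ on $K_0$. A monomial in $v',v'',\dots$ which occurs in $g^{(J-k)}$ has total order $\le J-k$. Its coefficient is a combination of iterated derivatives of $g$ by the $\partial_i$. Their length is the degree of the monomial, plus the difference between $J-k$ and its total order.

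It follows first that a monomial of $U_{i,l}$ of degree $e\ge2$ in $Y$ has weight $w\le J-se\le l$. It follows next that, on a fixed model of $K_s$, the coefficient of a monomial of degree $e$ and weight $w$ has poles of order $O(1+e+l-w)$ along a fixed divisor.

Let $m$ be an integer. For a monomial of weight $w\le m$, define its \emph{level} as its degree plus $2(m-w)$. For a suitable very ample divisor $\Theta$, independent of $m$, the substitution $\Gamma^{-1}U$ is the identity plus terms which raise the level. A term which raises it by $k$ has its coefficient in $H^0(k\Theta)$. The inverse substitution has the same property.

Put $V_{i,l}:=U_{i,l}/d_i$, so that $V=B\,\Gamma^{-1}U$. The coefficient of a monomial $V^{\mu'}$ in $Y^\mu$ then lies in $H^0(C\operatorname{lev}(\mu')\Theta)$. Over the chart, its poles are bounded by $(\operatorname{lev}\mu'-\operatorname{lev}\mu)\Theta$.

\smallskip\emph{Step 2: typical monomials.} Give to each pair formed of an integer $m$ and a monomial of weight $\le m$ a probability proportional to $e^{-\tau m}$. The exponents of the $Y_{i,l}$ and the difference $m-w$ are then independent geometric variables.

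As $\tau\to0$, the partial degree $\deg_i$ in the variables $Y_{i,l}$, $l\ge1$, has mean $\sim\tau^{-1}\log(1/\tau)$. Let $N$ be the integer part of this mean. The centered moments of $\deg_i$ of order $p$ are $O(\tau^{-p})$, and so are the moments of $m-w$.

Fix $\eta>0$. Call a monomial \emph{typical} if $m-w\le\eta N$ and $|\deg_i-N|\le\eta N$ for all $i$. Let $p$ be the transcendence degree of $K_s$. The moment bounds show that, for a suitable $m=m(\tau)$:
\[
\sum_{\mu\ \text{not typical}}(N+\operatorname{lev}\mu)^p=o\big(N^p\cdot\#\{\text{typical }\mu\}\big).
\]

\smallskip\emph{Step 3: the auxiliary polynomial.} Look for $Q=\sum q_\mu Y^\mu$, with $\mu$ typical and $q_\mu\in H^0(\lfloor\eta N\rfloor\Theta)$, whose expansion in the variables $V$ of each chart contains only typical monomials. By Steps~1 and~2, there are more unknowns than linear conditions. So such a $Q\neq0$ exists.

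The levels of two typical monomials differ by $O(\eta N)$. Moreover $V^{\mu'}=U^{\mu'}\prod d_i^{-\deg_i\mu'}$. Therefore, over each chart, the poles of $(\det\Gamma)^NQ$ are bounded by $C\eta N\Theta$ plus a divisor of degree zero. Since $\det\Gamma$ generates $\det G$, and $Q$ is a nonzero element of $\cL$, we get:
\[
N\deg G\le C\eta N\deg\Theta.
\]
Let $\eta\to0$.
\endproof

\proof[Proof of Proposition~\ref{roth}]
The integral map $\iota$ kills $\Omega^+$. Suppose that some $E^+=\Omega_Z^{>0}$ is not torsion, and put $c:=\mu_{\min}(E^+)>0$.

Apply Proposition~\ref{miy} to $(\X,\epsilon\HH)$ over $\Bbbk(t)$, with $P=\Omega^{>-c/(2n)}$. By Lemma~\ref{HN}, the span $I$ must be zero. Hence some $E=\Omega_{Z'}^{>-c/(2n)}$ contains $E^+$, the $dt_s$ and the $dx_i$. Shrink $\cL$ so that it is as in~\eqref{tower} and still contains all these data. Its integer $r$ is at most $n$.

Let $E_k$ and $E_k^+$ be the spans in $\Omega/\sT$ of the derivatives of order $\le k$ of $E$ and of $E^+$. Then $\dim E^+_k\ge k$ and $\dim E_k=rk+O(1)$. Filter $E_k$ first by the $E_i^+$, then by the $E_k^++E_i$. Each graded piece is the image of $E^+$, respectively of $E$, under an integral map. So:
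\[
\hdeg E_k\ge ck-\frac c{2n}\big(rk+O(1)\big)\longrightarrow\infty .
\]

Now filter $E_k$ by the $\Omega_j$. Since $E_k$ has bounded codimension in $\Omega_{k+O(1)}/\sT$, all but $O(1)$ of its nonzero graded pieces have dimension $r$. After applying a power of $\delta$, each piece injects integrally into a lattice $G$ as in Lemma~\ref{sym}. So the pieces of dimension $r$ have degree $\le0$.

We may take all these $G$ above one fixed such lattice $G_0$. The quotients of $G_0$, hence those of $G$, have degrees $\ge-C$. So the subspaces of $G$ have degree $\le C$. Therefore $\hdeg E_k=O(1)$, a contradiction.
\endproof

\section{From Hypersurfaces to Calabi-Yau Pairs}\label{CY}

Let $\Omega_t\subset\Omega$ be the span of the $dt_s$.

\begin{Proposition}\label{obs}
Under~\eqref{hyp}, one has $\Omega^+\cap\Omega_t\ne0$.
\end{Proposition}

We need two lemmas. The second is a standard use of raising operators, as in~\cite{Mc}.

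\begin{Lemma}\label{ht}
Let $I\subset\Omega/\Omega^+$ be finite-dimensional, and let $b\in\cL_0^k$. Then the space $W:=\{\varphi\in\cL^k:\varphi\cdot db\in I\}$ has height $\le-\hdeg I$.
\end{Lemma}

\proof
The height of $W$ is $\deg(\cL^k/W)$. This lattice maps integrally and bijectively onto $I'/I$, for some $I'\supset I$. By Lemma~\ref{HN}, $\hdeg I'\le0$.
\endproof

\begin{Lemma}\label{factor}
A nonzero homogeneous polynomial of degree $c\le e$, on the space of forms of degree $e$, does not vanish on all forms which have a linear factor.
\end{Lemma}

\proof
Let $\Phi$ be its polarization, and put $\varphi(y_1,\dots,y_c):=\Phi(y_1^e,\dots,y_c^e)$ for linear forms $y_i$. Vanishing on all multiples of all linear forms $y$ would give $D_c\cdots D_1\varphi=0$, where $D_i:=y\cdot\partial/\partial y_i$. But $D_i$ is a lowering operator of $\mathfrak{sl}_2$, applied here to a vector of positive weight $e-(i-1)$. So it does not kill this vector.
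\endproof

\proof[Proof of Proposition~\ref{obs}]
Assume that $\Omega^+\cap\Omega_t=0$. Let $S\subset\P^n$ be the Zariski closure of $x$ over $\cL_0$, and let $\cH$ be its Hilbert function. The variety $S$ is geometrically integral, and it has positive dimension because $\deg A=1$. It belongs to a covering family of subvarieties of $\X$. So it has nonnegative Kodaira dimension, and $(S,D)$ is of logarithmic general type.

\smallskip\emph{Step 1: $\dim S\ge2$.} We follow Grauert~\cite{Gr}. Suppose that $S$ is a curve, and normalize it. By~\eqref{hyp}, $\delta$ preserves $\cL_0$. The logarithmic lifts of $\delta|_{\cL_0}$ form a torsor over $S$ under $T_S(-D)$. The derivation $\delta$ is a point of this torsor above $x$, and the pullback of the divisor at infinity has degree zero.

If the torsor is nontrivial, this divisor is ample, because a nonsplit extension of an ample line bundle by $\cO_S$ is ample~\cite{Ha}. Then $x$ has height zero.

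If the torsor has a section $\partial$, then $\delta-\partial$ is an integral section of a line bundle of negative degree, so it vanishes. The moduli point of the pointed curve $(S,D,x)$ is then killed by $\delta$, hence defined over $\cL_0$. So $x$ is algebraic over $\cL_0$. Both cases are absurd.

\smallskip\emph{Step 2: eliminating coordinates.} Renumber so that $1,x_1,\dots,x_\ell$ is a basis over $\cL_0$ of the span of the coordinates. Then $S$ spans a $\P^\ell$, and $\ell\ge3$. For $i>\ell$, write $x_i=\sum_{j\le\ell}a_{ij}x_j$, with $x_0=1$.

For $\ell\le m\le n$, substitute $\sum_ja_{ij}X_j$ for $X_i$, for all $i>m$. Denote this operation by $\operatorname{res}$, and put $F_m:=\operatorname{res}F$, $G_i:=\operatorname{res}(\partial F/\partial X_i)$. The form $F_m$ is nonzero, since $\X$ is not uniruled. Applying $d$ to coefficients:
\[
dF_m=\operatorname{res}(dF)+\textstyle\sum_{i>m,\ j\le\ell}G_iX_j\,da_{ij}.
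\]
Let $W_m$ be the space of linear functionals $\varphi$, on forms of degree $d$ in $X_0,\dots,X_m$, such that $\varphi(dF_m)+\sum_{j=1}^m\omega_jdx_j\in\Omega^+$ for some $\omega\in\cL^m$. It contains the evaluation at $x$.

Since $\Omega^+\cap\Omega_t=0$, the functional $\varphi$ is determined by $\omega$ and by the numbers $\varphi(G_iX_j)$. Applying $\iota$ gives one linear relation between these, which is nontrivial because $\delta x\ne0$. Hence:
\begin{equation}\label{dimW}
\dim W_m\le m+(\ell+1)(n-m)-1 .
\end{equation}

\smallskip\emph{Step 3: the Calabi-Yau pair.} Put $w:=n+1-m$. Let $G$ be a general form over $\Bbbk$ of degree $d-w$ in $X_0,\dots,X_m$. Write $F_m=F^0+bG$, where $F^0$ lies in a fixed complement of the multiples of $G$. Let $k_0\subset\cL_0$ be generated by the coefficients of $F^0$. We claim:
\begin{equation}\label{claim}
\text{if $x_1,\dots,x_m$ are algebraically independent over $k_0$, then }\ \cH(w)\le\dim W_m .
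\end{equation}

Since $\deg G+\epsilon\ge m+1$, there is a nonzero $m$-form on $\P^m$ with logarithmic poles along $\{G=0\}+\epsilon\HH$. Let $Y\to\P^m_{k_0}$ be a resolution of the rational section $F^0/G$ of $\cO(w)$. As $\{G=0\}$ is smooth, the form has poles on $Y$ only along its strict transform and over $\epsilon\HH$. This strict transform is a pole of $F^0(x)/G(x)=-b(x)$. It has degree zero, because the coefficients of $b$ lie in $\cL_0$.

So Proposition~\ref{miy} applies, with $P=\Omega^++\cL\,dk_0$. The span of $dk_0$ in $\Omega/\Omega^+$ has $\hdeg\ge0$. Thus the span $I$ of $dk_0,dx_1,\dots,dx_m$ in $\Omega/\Omega^+$ has $\hdeg I\ge0$.

By Lemma~\ref{ht}, the functionals $\varphi$ on forms of degree $w$ such that $\varphi(db)\in I$ form a space defined over $\cL_0$. It contains the evaluation at $x$, so its dimension is $\ge\cH(w)$. Each of its elements is the restriction of an element of $W_m$ to the multiples of $G$. This proves~\eqref{claim}.

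\smallskip\emph{Step 4: weights $1$ and $2$.} The only linear relation between the $dt_s$ and the $dx_i$ is the differential of $F(x)=0$. For $m=n$ it involves $db$, since $G(x)\ne0$. So~\eqref{claim} applies, and gives $\ell+1\le n-1$.

Now take $m=n-1$. Let $\widetilde W$ be the space of functionals $\varphi$ such that $\varphi(dF_{n-1})$ lies in the span of $dx_1,\dots,dx_{n-1}$ in $\Omega$. The forms $dt_s,dx_1,\dots,dx_{n-1}$ are independent. Hence the map $\varphi\mapsto\big(\varphi(\Gamma X_j)\big)_{j\le\ell}$ is injective on $\widetilde W$ for $\Gamma=G_n$.

A maximal minor of this map is a polynomial in $\Gamma$, of degree $\dim\widetilde W\le\ell+1\le d-1$. By Lemma~\ref{factor}, the map remains injective when $\Gamma$ is the product of a general linear form and a general form $G$ of degree $d-2$. So no nonzero element of $\widetilde W$ kills the multiples of $G$.

This means that the coefficients of $dF^0$ and $dx_1,\dots,dx_{n-1}$ are independent. Therefore~\eqref{claim} and~\eqref{dimW} give:
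\begin{equation}\label{H2}
\cH(2)\le n+\ell-1 .
\end{equation}

On the other hand, $\cH(2)\ge4\ell-2$. To see this, use Castelnuovo's method of successive hyperplane sections~\cite[Chapter~3]{Har}. If $\dim S\ge3$, it gives $\cH(2)\ge(\ell+1)+\ell+(\ell-1)+(\ell-2)$. If $S$ is a surface, it is not ruled, so it has degree $\ge2\ell-2$ by Clifford's theorem. Its general zero-dimensional linear section then imposes at least $2\ell-3$ conditions on quadrics, and $\cH(2)\ge(\ell+1)+\ell+(2\ell-3)$. With~\eqref{H2}, we get:
\[
w_0:=n+1-2\ell\ \ge\ \ell .
\]

\smallskip\emph{Step 5: a Wronskian.} The argument of this step is adapted from~\cite[\S2.1]{GHX1}. Take $m=\ell$. The bundle of logarithmic forms of $(\P^\ell,\epsilon\HH)$ has degree $-(\ell+1-\epsilon)$, and its subspaces have degree $\le0$. By Lemma~\ref{ht}, $W_\ell$ has height $\le\ell+1-\epsilon$. By the same lemma, $U:=\{\varphi:\varphi(dF_\ell)\in\Omega^+\}$ is defined over $\cL_0$. Put $l:=\dim W_\ell/U\le\ell$, and $w:=n+1-\ell-l$.

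Suppose that $\cH(w)>\dim U$. Let $y$ be a linear form with indeterminate coefficients. There is a form $b$ of degree $w$, with coefficients in $\cL_0[y]$, such that $b(x)\ne0$ and such that $U$ kills $b\,y^{d-w}$.

For $\varphi\in W_\ell$, the polynomials $\varphi(b\,y^{d-w})\in\cL[y]$ form a space of dimension $\le l$ and of height $\le\ell+1-\epsilon$. This space contains $b(x)\,y(x)^{d-w}$. It has a nonzero generalized Wronskian, which involves derivatives of order $\le l-1$. This Wronskian has height $\le\ell+1-\epsilon$, and is divisible by $y(x)^{d-w-l+1}$.

Heights of polynomials add under multiplication, and $y(x)$ has height $1$. So $d-w-l+1\le\ell+1-\epsilon$, that is, $d\le n+1-\epsilon$, which is false.

Hence $\cH(w)\le\dim U$. Since $\cH$ is strictly increasing, \eqref{dimW} yields:
\[
\cH(w_0)\le\dim U-(\ell-l)<(\ell+1)(n-\ell)=(\ell+1)(w_0+\ell-1).
\]
For $\ell=3$, the surface $S\subset\P^3$ has degree $\ge4$, so $\cH(w_0)\ge2w_0^2+2\ge4(w_0+2)$. For $\ell\ge4$, hyperplane sections give:
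\[
\cH(w_0)\ge(\ell-1)\binom{w_0+1}2+w_0+1\ge(\ell+1)(w_0+\ell-1).
\]
Indeed, at $w_0=\ell$ the last inequality reads $(\ell-1)(\ell-4)\ge0$, and its left side grows faster with $w_0$. Both cases are contradictory.
\endproof

\section{Final Majorations}\label{final}

\proof[Proof of Proposition~\ref{alg}]
The fraction field $\cL$ of $\cB/\p$ is differentially algebraic over $\cK$. Let $\sN\subset\Omega$ be the span of the contact forms.

At each finite order, the $dt_s$ and the contact forms span the conormal space of the foliation defined by the $e_i$. This space is finite-dimensional, $\delta$-stable and killed by $\iota$. Moreover $\Omega$ is spanned by $\sN$ and $d\cK$, and the space $\sT^0$ of $\cK$ lies in $\sN+\Omega_t$. Hence:
\[
\sT^0=\sN+\Omega_t .
\]

Every identity used below involves finitely many elements of $\cB$. It holds modulo a finite set $\mathfrak f\subset\p$, after inverting some $\beta\notin\p$. We enlarge $\mathfrak f$ and $\beta$ accordingly. If $\sN\cap\Omega_t\ne0$, no contact frame exists where $\mathfrak f=0$ and $\beta\ne0$, and $\sigma=1$ works. So assume that $\sT^0=\sN\oplus\Omega_t$.

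Call \emph{exceptional} any finite sum of polar divisors of:
\begin{itemize}
\item[(i)] the contractions $\iota\colon\Omega_Z\to\cL$;
\item[(ii)] the projections along $\sN$ of $\Omega_Z\cap\sT^0$ to the trivial lattice $\Omega_t$;
\item[(iii)] the elements $c\in\cL$ with $\delta c=0$.
\end{itemize}
In $\varinjlim\operatorname{Pic}(Z)\otimes\mathbb Q$, let $\mathcal C$ be the cone generated by the effective divisors and the negatives of the exceptional ones.

For every class $E$, we have $kA\pm E\in\mathcal C$ when $k$ is large. It suffices to check this for the polar divisors of generators of $\cL$. For $x$ it is clear, and for $t$ it follows from~(iii). For the derivatives of $x$, it follows from~(i). For the $\xi$, it follows by induction from~(ii), because $\sum(\partial_sa)\,dt_s$ is the projection of $da-\sum(e_ia)\,dg_i$.

Suppose that $-A\notin\mathcal C$. Then the Hahn-Banach theorem gives a degree with $\deg A=1$ which vanishes on all exceptional divisors. It satisfies~\eqref{hyp}. By Proposition~\ref{roth}, $\Omega^+\subset\sT^0$. The projections~(ii) are integral, so they kill $\Omega^+$. Thus $\Omega^+\subset\sN$, contrary to Proposition~\ref{obs}.

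Hence $-A\in\mathcal C$, and so $\mathcal C$ contains every class. Let $E$ be the sum of the polar divisors of $(x_1,\dots,x_n)$ and of $1/a_0$. We obtain $\sigma\in\cL^*$ and an exceptional divisor $\Pi$, on some model $Z'$, such that:
\[
\operatorname{div}\sigma\ge E-\Pi .
\]

Now let $\phi$ be an admissible disc with $\phi(\mathfrak f)=0$ and $\phi(\beta)(0)\ne0$. It defines an analytic map $\D\to Z'$ which avoids $D$. The finitely many $c_i$ of type~(iii) are constant on it. A contact frame has norm $\le1$ on each $\Omega_Z$, so the divisors~(ii) contribute nothing.

Let $a$ be a product of one of $1,x_1,\dots,x_n$ and one of $1,1/a_0$. For a suitable $m$, we get, outside a discrete subset of $\D$:
\[
|\sigma a|\le\max(1,\|\phi'\|)^m\,\max_i(1,|c_i|)^m ,
\]
where $\|\phi'\|$ is the norm of the derivative in the logarithmic tangent bundle of $Z'$.

This norm is locally bounded, so $\phi(\sigma a)$ has no poles. It is $\le1/r$ on all but a discrete set of circles $|\zeta|=r$. Indeed, $|\varphi'/\varphi|\le1/r$ for any meromorphic function $\varphi$ without zeros or poles on the circle. Apply the maximum principle and let $r\to1$. This gives $|\sigma a|\le\max_i(1,|c_i|)^m$ at $\zeta=0$, as required.
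\endproof

\end{document}
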